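\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\E{\mathbb{E}}
\def\F{\mathbb{F}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\DeclareMathOperator{\dist}{dist}

\title[Non-Bernoulli principal algebraic actions]{Non-Bernoulli principal algebraic actions with completely positive entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An element $f$ of the integral group ring of a countable group defines an action by automorphisms of a compact abelian group $X_f$, called a principal algebraic action. For $\Z^d$, such an action is Bernoulli as soon as it has completely positive entropy. We show that this fails for amenable groups. We exhibit an element with eight terms in the group ring of the lamplighter group whose principal action has entropy $\frac14\log 5$, has completely positive entropy, and is not a factor of any Bernoulli shift. We also obtain infinitely many such actions with the same entropy, none a factor of another, and an example of finite entropy in which $X_f$ is connected. The proofs rest on a lower bound for the mean error incurred when a typical configuration is approximated from a coset of a subgroup of negligible codimension. The bound follows from an entropy recursion whose total loss is the expected number of visits of a transient Markov chain to the origin.
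\end{abstract}

\maketitle

\section{Introduction}

Actions by automorphisms of compact abelian groups, known as algebraic actions, are among the few measure-preserving systems for which isomorphism questions can often be answered completely. Every ergodic automorphism of a compact metrizable abelian group is isomorphic to a Bernoulli shift. By a theorem of Rudolph and Schmidt \cite{RS}, so is every algebraic $\Z^d$-action with completely positive entropy.

For noncommutative groups the most studied algebraic actions are the principal ones, which are defined by a single linear equation with integer coefficients. When the acting group is amenable, their entropy is understood and the Ornstein theory of Bernoulli shifts is available. It is therefore natural to ask whether a principal action with completely positive entropy must be Bernoulli. The question for principal actions appears in the survey of Bowen \cite{Bow}, and Hayes \cite{Hay} records the question for algebraic actions of amenable groups as open.

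Our first result is a negative answer. It is given by an explicit principal action of the lamplighter group with finite entropy, and it extends to every amenable group containing the lamplighter group.

Our second result identifies the obstruction. On a window of $4^n$ sites, fixing only $3^n$ linear parameters confines a configuration to a set whose mean distance from a typical configuration is bounded below by an absolute constant. A factor of a Bernoulli shift cannot behave in this way.

Thirdly, we use the obstruction to produce further examples. Entropy is far from being a complete invariant of principal actions with completely positive entropy, and the failure of the Bernoulli property persists on connected groups. All of our constructions use torsion in the acting group. They say nothing about torsion-free groups, such as the Heisenberg group.

Sections \ref{Sect:Main}--\ref{Sect:Further} contain the statements, and the proofs follow a discussion of earlier work.

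\section{A principal action of the lamplighter group}\label{Sect:Main}

Let $\Gamma$ be a countable group and let $\T=\R/\Z$. The group acts on $\T^\Gamma$ by $(\gamma x)(g)=x(\gamma^{-1}g)$.

\begin{defn}
For $f=\sum_g f_g\, g\in\Z[\Gamma]$, the \emph{principal action} defined by $f$ is the action of $\Gamma$ on the compact group
\[
X_f^\Gamma=\Bigl\{x\in\T^\Gamma:\ \sum_g f_g\,x(\gamma g)=0\text{ for all }\gamma\in\Gamma\Bigr\},
\]
equipped with its Haar probability measure. We write $X_f$ when $\Gamma$ is understood.
\end{defn}

A \emph{Bernoulli shift} is the shift action on $\Omega^\Gamma$ with an i.i.d.\ measure. Here $\Omega$ is any standard probability space, so infinite entropy is allowed. An action of an amenable group has \emph{completely positive entropy} if every nontrivial finite partition has positive dynamical entropy.

Let $H=\{1,u,v,uv\}\cong(\Z/2)^2$, and let
\[
G=H\wr\Z=\Lambda\rtimes\langle t\rangle,\qquad \Lambda=\bigoplus_{j\in\Z}H_j,\qquad H_j=t^jHt^{-j}.
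\]
The group $G$ is isomorphic to a subgroup of index two in the lamplighter group $\Z/2\wr\Z$. Define
\begin{equation}\label{Eqn:f}
f=(2+u+v+uv)-(11+u+v-9uv)\,t\ \in\ \Z[G].
\end{equation}

\begin{thm}[A non-Bernoulli principal action]\label{Thm:Main}
Let $\Gamma$ be a countable amenable group containing $G$, and let $f$ be given by \eqref{Eqn:f}. Then the principal action of $\Gamma$ on $X_f^\Gamma$
\begin{enumerate}
\item has entropy $\frac14\log5$;
\item has completely positive entropy;
\item is not a factor of a Bernoulli shift, even after restriction to the subgroup $\Lambda$.
\end{enumerate}
\end{thm}

The theorem is proved in Section \ref{Sect:Proofs}. It applies to some finitely presented metabelian groups, since $G$ embeds in such a group \cite{Baum}.

\begin{rmk}[Algebraic factors with finite alphabet]
The action in Theorem \ref{Thm:Main} does not owe part (3) to an algebraic factor with a finite alphabet. Every such factor is a factor of a Bernoulli shift.

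Indeed, $f$ is not a zero divisor, as its coefficient of $t^0$ is invertible in $\mathbb{Q}[H]$. By duality, the convolution map on $\T^\Gamma$ with kernel $X_f$ is onto. For $N\geq1$, this map identifies $\{y:Ny\in X_f\}/X_f$ with $(\Z/N)^\Gamma$. Multiplication by $N$ carries this quotient onto $X_f/NX_f$, and every algebraic factor of exponent $N$ is a quotient of $X_f/NX_f$.
\end{rmk}

\section{The obstruction}\label{Sect:Obstruction}

We view $x\in\T^G$ as a sequence of \emph{layers} $x_j:\Lambda\to\T$, given by $x_j(\lambda)=x(\lambda t^j)$. For $h\in H$ put $h_j=t^jht^{-j}$. An element $c=\sum_{h\in H}c_hh$ acts on functions on $\Lambda$ through the $j$th lamp:
\[
(c^{(j)}y)(\lambda)=\sum_{h\in H}c_h\,y(\lambda h_j).
\]
For the sake of a later example we introduce a parameter $\kappa$ that commutes with $H$, and set
\begin{equation}\label{Eqn:ab}
\begin{gathered}
\sigma=1+u+v+uv,\qquad p=1+4\kappa,\\
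a=1+\kappa\sigma,\qquad b=\sigma+2p(1-uv).
\end{gathered}
\end{equation}
When $\kappa=1$ we have $p=5$ and $f=a-bt$, and $x$ lies in $X_f$ exactly when
\begin{equation}\label{Eqn:Layers}
a^{(j)}x_j=b^{(j)}x_{j+1}
\end{equation}
for all $j\in\Z$.

The four characters of $H$ are eigenfunctions of $a$ and $b$, with the eigenvalues $a(\chi)$ and $b(\chi)$ shown in Table \ref{Table}. Let $S=\{\chi_0,\chi_1,\chi_2\}$. For $\chi\in S$ we have $a(\chi)^{-1}b(\chi)=4p^{\varepsilon(\chi)}$, with $\varepsilon(\chi)$ as in the table.

\begin{table}[h]
\begin{tabular}{|c||c|c|c|c|c|}
\hline
$\chi$ & $\chi(u)$ & $\chi(v)$ & $a(\chi)$ & $b(\chi)$ & $\varepsilon(\chi)$\\
\hline\hline
$\chi_0$ & $1$ & $1$ & $p$ & $4$ & $-1$\\ \hline
$\chi_1$ & $1$ & $-1$ & $1$ & $4p$ & $+1$\\ \hline
$\chi_2$ & $-1$ & $1$ & $1$ & $4p$ & $+1$\\ \hline
$\chi_3$ & $-1$ & $-1$ & $1$ & $0$ & \\ \hline
\end{tabular}
\vspace{2mm}
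\caption{The characters of $H$ and the eigenvalues of $a$ and $b$.}\label{Table}
\end{table}

For the rest of this section $\kappa$ is a $d\times d$ integer matrix such that
\begin{equation}\label{Eqn:Assumption}
\det p=5^d\qquad\text{and}\qquad\|p^{-1}\|_{\ell^\infty\to\ell^\infty}\leq1 .
\end{equation}
Theorem \ref{Thm:Main} needs only $d=1$ and $\kappa=1$. Let $\Lambda_n=H_0\times\dots\times H_{n-1}$, a group of order $4^n$. Let $\cY_n$ be the compact group of tuples $y=(y_0,\dots,y_n)$ of functions $y_j:\Lambda_n\to\T^d$ that satisfy \eqref{Eqn:Layers} for $0\leq j<n$.

\begin{defn}
A word $w=w_0\cdots w_{j-1}$ of characters of $H$ defines a character $\chi_w$ of $\Lambda_j$. For $w\in S^j$ with $j\leq n$, and $y\in\cY_n$, let
\[
c_w(y)=\sum_{\lambda\in\Lambda_j}\chi_w(\lambda)\,y_j(\lambda)\ \in\ \T^d .
\]
Define integers $r(w)\geq0$ by
\begin{equation}\label{Eqn:r}
r(\varnothing)=0,\qquad r(w\chi)=\max\{r(w),1\}+\varepsilon(\chi).
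\end{equation}
The \emph{state of $y$ at level $j$} is
\[
\Phi_j(y)=\bigl(p^{\,r(w)}c_w(y)\bigr)_{w\in S^j}\ \in\ (\T^d)^{S^j}.
\]
\end{defn}

Write $\|\theta\|$ for the distance from $\theta\in\T$ to $0$. For a finite set $I$ and $y\in\T^I$, write $|y|$ for the average of $\|y(i)\|$ over $i\in I$, and write $\dist$ for the distance defined by $|y-y'|$. We apply this to the bottom layer $y_0$, which has $d4^n$ scalar coordinates. For $\xi\in(\T^d)^{S^n}$ let
\[
Z_\xi=\{y_0:\ y\in\cY_n,\ \Phi_n(y)=\xi\}.
\]
The next theorem says that a few of these sets approximate every configuration, although none of them approximates well on average. Its proof is in Section \ref{Sect:Bound}.

\begin{thm}[Approximation with a prescribed state]\label{Thm:Bound}
Assume \eqref{Eqn:Assumption}, and let $n\geq1$.
\begin{enumerate}
\item Every $Z_\xi$ is non-empty. For each $\delta>0$ there is a family of at most $\lceil3^n/\delta\rceil^{d3^n}$ of these sets such that, for every $y\in\cY_n$, the layer $y_0$ is within distance $\delta$ of one of them.
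\item Let $y$ be a random element of $\cY_n$ such that $(c_w(y))_{w\in S^n}$ is Haar distributed. Then for every $\xi$,
\[
\E\,\dist(y_0,Z_\xi)\ \geq\ \frac1{50e}.
\]
\end{enumerate}
\end{thm}

\begin{rmk}[Roles of the characters]
The character $\chi_3$ is annihilated by $b$, which is why the state has dimension $d3^n$ and not $d4^n$. The character $\chi_0$ supplies entropy, because solving \eqref{Eqn:Layers} for $x_j$ involves a division by $p$. The characters $\chi_1$ and $\chi_2$ multiply by $p$, and so erase the choices made in such divisions. They outnumber $\chi_0$, and for this reason the choices made in distant layers have a summable effect on layer zero.
\end{rmk}

\section{Further examples}\label{Sect:Further}

Bernoulli shifts of an infinite amenable group are classified by their entropy \cite{OW}. The same is then true of algebraic $\Z^d$-actions with completely positive entropy. The lamplighter group behaves differently.

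\begin{thm}[Many actions with the same entropy]\label{Thm:Many}
There are elements $f_0,f_1,\ldots$ of $\Z[\Z/2\wr\Z]$ whose principal actions all have completely positive entropy and entropy $\frac14\log5$, and such that $X_{f_k}$ is not a measurable factor of $X_{f_l}$ for any $k\neq l$.
\end{thm}

For an example on a connected group we adjoin a central generator $z$ of infinite order, and let a polynomial in $z$ play the part of the number $5$.

\begin{thm}[A connected example]\label{Thm:Connected}
Let $G'=G\times\langle z\rangle$, and let $f'=a-bt\in\Z[G']$, where $a$ and $b$ are given by \eqref{Eqn:ab} with $\kappa=1+z$. Then $X_{f'}$ is connected. The action of $G'$ on it has finite entropy and completely positive entropy, and is not a factor of a Bernoulli shift.
\end{thm}

These theorems are proved in Sections \ref{Sect:Proofs} and \ref{Sect:Connected}, respectively.

\section{Related work}

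Katznelson \cite{Kat} proved that ergodic toral automorphisms are Bernoulli. Lind \cite{Lind} and Miles and Thomas \cite{MT} extended this to compact groups, and Rudolph and Schmidt \cite{RS} treated algebraic $\Z^d$-actions. For principal actions of amenable groups, the identification of entropy with the logarithm of a Fuglede--Kadison determinant was begun by Deninger \cite{Den} and completed by Li and Thom \cite{LT}.

Lind and Schmidt \cite[Problem 7.12]{LS15} asked whether completely positive entropy implies the Bernoulli property for algebraic actions of the Heisenberg group. Hayes \cite{Hay} showed that certain lopsided and harmonic principal actions of left-orderable groups are factors of Bernoulli shifts, and Lind and Schmidt \cite{LS22} found explicit isomorphisms with Bernoulli shifts in some lopsided cases. For groups with property (T), Popa \cite{Popa} gave algebraic actions that are factors of Bernoulli shifts without being Bernoulli. His obstruction is cohomological and depends on non-amenability.

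Outside the algebraic setting, non-Bernoulli transformations with completely positive entropy go back to Ornstein \cite{Orn}, and Kalikow \cite{Kal} showed that the $T,T^{-1}$ transformation is one. Dooley, Golodets, Rudolph and Sinel'shchikov \cite{DGRS} transferred such examples to other amenable groups by co-induction, which is also how we pass from $G$ to $\Gamma$.

Several of our tools are borrowed. Fourier analysis in the lamp variables is the standard way to study group rings of wreath products, as in the work of Dicks and Schick \cite{DS} on the spectral measure found by Grigorchuk and \.Zuk \cite{GZ}. The link between summable homoclinic points and completely positive entropy is due to Lind and Schmidt \cite{LS99} and Chung and Li \cite{CL}, and Lemma \ref{Lemma:CPE} is a consequence of the results of \cite{CL}. Lemma \ref{Lemma:Concentration} is a form of the well-known extremality, or almost blowing-up, property of Bernoulli factors \cite{OW,MS}. We include short proofs of both lemmas. Inequality \eqref{Eqn:Shearer} is in the spirit of Shearer's inequality \cite{CGFS}.

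\subsection{Organization of the proofs}

Section \ref{Sect:Background} collects preliminary facts. Section \ref{Sect:CPE} establishes completely positive entropy for both $f$ and $f'$, and Section \ref{Sect:Bound} proves Theorem \ref{Thm:Bound}. The remaining theorems are deduced in Sections \ref{Sect:Proofs} and \ref{Sect:Connected}. The entropy of $X_f$ is computed in Appendix \ref{Sect:Entropy}.

\section{Definitions and background}\label{Sect:Background}

\subsection{Two identities}

For a character $\chi$ of $H$ let $\sigma_\chi=\sum_h\chi(h)h$. Then $\sigma_\chi^2=4\sigma_\chi$, and $\sigma_\chi\sigma_{\chi'}=0$ for $\chi\neq\chi'$. Moreover $\sigma=\sigma_{\chi_0}$ and $b=\sigma+p(\sigma_{\chi_1}+\sigma_{\chi_2})$. Using $p-4\kappa=1$, we obtain
\begin{equation}\label{Eqn:Identities}
(p-\kappa\sigma)\,a=p,\qquad(p-\kappa\sigma)\,b=\sum_{\chi\in S}p^{\,1+\varepsilon(\chi)}\sigma_\chi .
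\end{equation}

\subsection{Relative entropy on tori}

For a random element $\xi$ of a finite-dimensional torus, let $D(\xi)\in[0,\infty]$ be the relative entropy of its law with respect to Haar measure. We use the following facts.

\begin{enumerate}
\item[(D1)] If $M$ is a surjective homomorphism of tori, then $D(M\xi)\leq D(\xi)$.
\item[(D2)] On a product of tori, $\sum_iD(\xi_i)\leq D(\xi_1,\dots,\xi_k)$.
\item[(D3)] If $M$ is surjective with finite kernel $K$, then $D(\xi)\leq D(M\xi)+\log|K|$.
\item[(D4)] If $\theta$ takes values in $\T$, then $D(\theta)\geq-\log(2e\,\E\|\theta\|)$.
\end{enumerate}

Facts (D1) and (D2) are the data processing inequality and superadditivity. For (D3), suppose that $M\xi$ has density $\varphi$. The average of the $K$-translates of the law of $\xi$ has density $\varphi\circ M$, so $\xi$ has a density bounded by $|K|\,\varphi\circ M$. Fact (D4) holds because the Laplace distribution maximizes differential entropy on $\R$ for a given first absolute moment.

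\subsection{A concentration lemma}

\begin{lemma}\label{Lemma:Concentration}
Let $\Sigma$ be a countable group, and let the $\T$-valued process $(Y(\gamma))_{\gamma\in\Sigma}$ be a factor of a Bernoulli shift over $\Sigma$. For every $\delta>0$ there is $\eta>0$ with the following property. Let $I\subset\Sigma$ be finite and non-empty, and let $\cZ$ be a family of at most $\frac12e^{\eta|I|}$ non-empty subsets of $\T^I$. If $Y|_I$ is almost surely within distance $\delta$ of some member of $\cZ$, then some $Z\in\cZ$ satisfies $\E\dist(Y|_I,Z)\leq4\delta$.
\end{lemma}

\begin{proof}
Write $Y(\gamma)=\psi(\gamma^{-1}\omega)$, where $\omega$ is i.i.d. Choose a function $\psi'$ that depends only on the coordinates in a non-empty finite set $B$ and satisfies $\E\|\psi-\psi'\|\leq\delta/2$. Put $Y'(\gamma)=\psi'(\gamma^{-1}\omega)$ and $\eta=\delta^2/|B|^3$.

By Markov's inequality, $Y|_I$ and $Y'|_I$ are within distance $\delta$ with probability at least $1/2$. Hence for some $Z\in\cZ$ the variable $V=\dist(Y'|_I,Z)$ satisfies
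\[
\mathbb{P}(V\leq2\delta)\geq\frac1{2|\cZ|}\geq e^{-\eta|I|}.
\]
Now $V$ is a function of at most $|B||I|$ independent variables, and changing one of them changes $V$ by at most $|B|/|I|$. If $\E V>3\delta$, McDiarmid's bounded differences inequality \cite{McD} would give $\mathbb{P}(V\leq2\delta)\leq e^{-2\eta|I|}$. Therefore $\E V\leq3\delta$, and the lemma follows.
\end{proof}

\section{Completely positive entropy}\label{Sect:CPE}

Call $y\in\T^\Gamma$ \emph{summable} if $\sum_g\|y(g)\|<\infty$. In the next proof $\mathsf H$ and $\mathsf I$ denote Shannon entropy and mutual information.

\begin{lemma}\label{Lemma:CPE}
Let $\Gamma$ be countable and amenable, and let $X\subset\T^\Gamma$ be a closed invariant subgroup in which the summable points are dense. Then Haar measure on $X$ has completely positive entropy.
\end{lemma}

\begin{proof}
Let $\alpha$ be a measurable map from $X$ to a finite set that is not almost surely constant. The set
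\[
K=\{y\in X:\ \alpha(x+y)=\alpha(x)\text{ for almost every }x\}
\]
is closed, by continuity of translation in $L^1$. It is not all of $X$, by Fubini's theorem. Choose a summable $y\in X\setminus K$. The formula $s(\omega)=\sum_\gamma\omega_\gamma\,(\gamma y)$ defines a continuous equivariant map $s:\{0,1\}^\Gamma\to X$.

Let $x$ be Haar distributed, and let $\omega$ consist of independent fair bits, independent of $x$. Then $x'=x+s(\omega)$ is Haar distributed. If $\mathsf H(\alpha(x')\mid x)$ were zero, then $s(\omega)-s(\omega')$ would lie in $K$ for almost every pair $(\omega,\omega')$. By continuity this would hold for every pair, giving $y\in K$. Hence $\mathsf I(\alpha(x');\omega\mid x)>0$. By martingale convergence there is a finite set $B\subset\Gamma$ with
\[
c:=\mathsf I\bigl(\alpha(x');\,\omega|_B\bigm|x\bigr)>0 .
\]

Any finite $F\subset\Gamma$ has a subset $F'$ with $|F'|\geq|F|/|B|^2$ such that the sets $\gamma^{-1}B$, $\gamma\in F'$, are disjoint. The restrictions of $\omega$ to these sets are independent given $x$, so
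\[
\mathsf H\bigl((\alpha(\gamma x'))_{\gamma\in F}\bigr)\geq\sum_{\gamma\in F'}\mathsf I\bigl(\alpha(\gamma x');\,\omega|_{\gamma^{-1}B}\bigm|x\bigr)\geq\frac{c\,|F|}{|B|^2}.
\]
Thus $\alpha$ has positive dynamical entropy.
\end{proof}

We verify the hypothesis of the lemma for $f$ and $f'$ together.
\begin{itemize}
\item For $f$, let $A=\T$ and $R=\Z\subset\R$. Here $p=5$.
\item For $f'$, let $A=\T^\Z$ and $R=\Z[z^{\pm1}]\subset\ell^1(\Z)$, with $z$ acting on sequences by $(z\theta)(i)=\theta(i-1)$. Here $p=5+4z$, which is invertible in $\ell^1(\Z)$. The layers of $x\in\T^{G'}$ are the functions $x_j:\Lambda\to A$ given by $x_j(\lambda)(i)=x(\lambda t^jz^{-i})$.
\end{itemize}
In both cases the principal action lives on the group $X$ of sequences of $A$-valued layers that satisfy \eqref{Eqn:Layers}, and $p:A\to A$ is onto. Let $A_k\subset A$ be the reduction of $p^{-k}R$ modulo one, and let $A_\infty=\bigcup_kA_k$. Elements of $A_\infty$ are summable. We have $A_0=0$, $A_k\subset A_{k+1}$ and $pA_{k+1}=A_k$.

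\begin{lemma}\label{Lemma:Ak}
The group $A_k$ is dense in $\ker p^k$, and $A_\infty$ is dense in $A$. Multiplication by $4$ is invertible on $A_k$ and on $\ker p^k$.
\end{lemma}

\begin{proof}
For $f$ all of this is clear, so consider $f'$. Lift $\theta\in\ker p^k$ to a bounded real sequence $\tilde\theta$. Then $p^k\tilde\theta$ is a bounded integer sequence. Applying $p^{-k}$ to its finite truncations gives elements of $A_k$ that converge to $\theta$.

A character of $A$ is a Laurent polynomial. If it annihilates $\ker p^k$, then it factors through $p^k$, and so is divisible by $(5+4z^{-1})^k$. Only the zero polynomial has this property for every $k$. Hence $A_\infty$ is dense.

Finally, $-4\kappa=1-p$ is a unit modulo $p^k$, and therefore so is $4$.
\end{proof}

\begin{prop}\label{Prop:Dense}
The summable points are dense in $X_f^G$ and in $X_{f'}^{G'}$.
\end{prop}

\begin{proof}
Every finite subset of $G$ lies in a left translate of one of the sets $W_n=\{\lambda t^j:\lambda\in\Lambda_n,\ 0\leq j\leq n\}$. The summable points form an invariant subgroup, so it suffices to approximate a given $x\in X$ on $W_n$. For a word $w$ of $n$ characters of $H$, call $(\theta_0,\dots,\theta_n)\in A^{n+1}$ a \emph{$w$-chain} if
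\begin{equation}\label{Eqn:Chain}
a(w_j)\,\theta_j=b(w_j)\,\theta_{j+1}
\end{equation}
for $0\leq j<n$.

\emph{Step 1: there are $w$-chains $(\theta_{j,w})_j$ such that $x_j=\sum_w\chi_w\theta_{j,w}$ on $\Lambda_n$ for $0\leq j\leq n$.}
For $j=n$, lift to real values and take the Fourier expansion. Suppose that the $\theta_{j+1,w}$ have been found, and choose any solutions $\theta'_{j,w}$ of \eqref{Eqn:Chain}. The function $g=x_j-\sum_w\chi_w\theta'_{j,w}$ satisfies $a^{(j)}g=0$, so $pg=0$ by \eqref{Eqn:Identities}. As $4$ is invertible on $\ker p$, there is a unique expansion $g=\sum_w\chi_wg_w$ with $g_w\in\ker p$. Uniqueness gives $a(w_j)g_w=0$, and we take $\theta_{j,w}=\theta'_{j,w}+g_w$.

\emph{Step 2: every $w$-chain is a limit of $w$-chains with entries in $A_\infty$.}
Choose $\theta_n^{(m)}\in A_\infty$ converging to $\theta_n$, and proceed downward in $j$. If $w_j\neq\chi_0$, put $\theta_j^{(m)}=b(w_j)\theta_{j+1}^{(m)}$. If $w_j=\chi_0$, we must solve $p\,\theta=4\theta_{j+1}^{(m)}$. A surjective homomorphism of compact groups is open, so these equations have solutions converging to $\theta_j$. Each equation has a solution in $A_\infty$, and $A_1$ is dense in $\ker p$. Its solutions in $A_\infty$ are therefore dense among all its solutions, and we can choose $\theta_j^{(m)}\in A_\infty$ converging to $\theta_j$.

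\emph{Step 3: if a $w$-chain has entries in $A_\infty$, then the configuration $(\chi_w\theta_j)_j$ on $W_n$ extends to a summable point of $X$.}
Suppose that $\theta_n\in A_k$. Extend $w$ to the interval $J=[-1,n+k-1]$ by putting $w_{-1}=\chi_3$, and $w_j=\chi_0$ for $j\geq n$. By Lemma \ref{Lemma:Ak} we can choose successively $\theta_{n+i}\in A_{k-i}$, for $1\leq i\leq k$, with $4\theta_{n+i}=p\,\theta_{n+i-1}$. Then $\theta_{n+k}=0$. Put $\theta_j=0$ for $j<0$ and for $j>n+k$. Since $b(\chi_3)=0$, equation \eqref{Eqn:Chain} holds for all $j\in J$.

Define $y_j=\chi_w\theta_j$ on the finite group $\bigoplus_{i\in J}H_i$, and $y_j=0$ elsewhere on $\Lambda$. Equation \eqref{Eqn:Layers} holds for $j\in J$ by \eqref{Eqn:Chain}. It holds for $j\notin J$ because then $y_j=y_{j+1}=0$. Thus $y$ is the required extension, and the three steps together prove the proposition.
\end{proof}

\section{The approximation bound}\label{Sect:Bound}

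Throughout this section we assume \eqref{Eqn:Assumption}. The group $\Lambda_n$ acts on $\cY_n$ by translating every layer: $(\lambda y)_j(\mu)=y_j(\lambda\mu)$. The main step is the following inequality, in which nothing is assumed about the law of $y$.

\begin{prop}\label{Prop:Recursion}
For every random element $y$ of $\cY_n$,
\[
\frac1{4^n}\sum_{\lambda\in\Lambda_n}D\bigl(y_0(\lambda)\bigr)\ \leq\ 3^{-n}D\bigl(\Phi_n(y)\bigr)+2d\log5 .
\]
\end{prop}

\begin{proof}
Fix $0\leq j<n$. We first relate the states at levels $j$ and $j+1$. Apply $(p-\kappa\sigma)^{(j)}$ to \eqref{Eqn:Layers}. By \eqref{Eqn:Identities}, for $\lambda\in\Lambda_j$ and $h\in H$,
\[
p\,y_j(\lambda h_j)=\sum_{\chi\in S}p^{\,1+\varepsilon(\chi)}\chi(h)\sum_{k\in H}\chi(k)\,y_{j+1}(\lambda k_j).
\]
Let $w\in S^j$. Multiply by $\chi_w(\lambda)$, sum over $\lambda\in\Lambda_j$, and apply the integer matrix $p^{\max\{r(w),1\}-1}$. By \eqref{Eqn:r} the result is
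\[
p^{\max\{r(w),1\}}\,c_w(h_jy)=\sum_{\chi\in S}\chi(h)\,p^{\,r(w\chi)}c_{w\chi}(y).
\]
Let $M_j$ be the endomorphism of $(\T^d)^{S^j}$ that applies $p$ to the coordinates with $r(w)=0$ and fixes the others. Define $\pi_h:(\T^d)^{S^{j+1}}\to(\T^d)^{S^j}$ by $(\pi_h\xi)_w=\sum_{\chi\in S}\chi(h)\xi_{w\chi}$. We have shown that for every $y\in\cY_n$,
\begin{equation}\label{Eqn:Transition}
M_j\Phi_j(h_jy)=\pi_h\Phi_{j+1}(y).
\end{equation}
The map $M_j$ is onto, and its kernel has $5^{dN_j}$ elements, where $N_j$ is the number of $w\in S^j$ with $r(w)=0$.

Next we claim that every random element $\xi$ of $(\T^d)^{S^{j+1}}$ satisfies
\begin{equation}\label{Eqn:Shearer}
\frac14\sum_{h\in H}D(\pi_h\xi)\leq\frac13D(\xi).
\end{equation}
The inverse of the character table of $H$ has no zero entry, so every $3\times3$ minor of the table is nonzero. For each three-element set $B\subset H$, the homomorphism $(\pi_h)_{h\in B}$ is therefore onto. Facts (D1) and (D2) give $\sum_{h\in B}D(\pi_h\xi)\leq D(\xi)$. Summing over the four sets $B$ proves \eqref{Eqn:Shearer}.

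For $0\leq j\leq n$, let $\Delta_j$ be the average of $3^{-j}D(\Phi_j(\lambda y))$ over $\lambda\in H_j\times\dots\times H_{n-1}$. Then $\Delta_n=3^{-n}D(\Phi_n(y))$. Since $\Phi_0(\lambda y)=y_0(\lambda)$, the quantity to be bounded is $\Delta_0$. Apply \eqref{Eqn:Transition} to $\lambda y$, where $\lambda\in H_{j+1}\times\dots\times H_{n-1}$. By (D3) and \eqref{Eqn:Shearer},
\[
\frac14\sum_{h\in H}D\bigl(\Phi_j(h_j\lambda y)\bigr)\leq\frac13D\bigl(\Phi_{j+1}(\lambda y)\bigr)+dN_j\log5 .
\]
Averaging over $\lambda$ and dividing by $3^j$ gives
\[
\Delta_j\leq\Delta_{j+1}+3^{-j}N_j\,d\log5 .
\]

It remains to show that $\sum_{j\geq0}3^{-j}N_j=2$. If the letters of $w$ are independent and uniform on $S$, then \eqref{Eqn:r} defines a Markov chain started at $0$, and the sum is its expected number of visits to $0$. From a positive state the chain moves up with probability $2/3$ and down with probability $1/3$. Started at $1$, it therefore reaches $0$ with probability $1/2$. Its transition law from $0$ is the same as from $1$. The probability of returning to $0$ is thus $1/2$, and the expected number of visits is $2$.
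\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Bound}]
(1) Let $\zeta\in(\R^d)^{S^n}$. For each $w\in S^n$ define real vectors
\[
\theta_{n,w}=4^{-n}p^{-r(w)}\zeta_w,\qquad\theta_{j,w}=4p^{\,\varepsilon(w_j)}\theta_{j+1,w}\quad(0\leq j<n).
\]
By Table \ref{Table}, the layers $\sum_w\chi_w\theta_{j,w}$, reduced modulo one, form an element $y^\zeta$ of $\cY_n$. Orthogonality of characters gives $\Phi_n(y^\zeta)=\zeta$ modulo one. In particular every $Z_\xi$ is non-empty.

We have $\theta_{0,w}=p^{-m}\zeta_w$ with $m=r(w)-\sum_j\varepsilon(w_j)$, and $m\geq0$ by \eqref{Eqn:r}. It follows from \eqref{Eqn:Assumption} that $|y^\zeta_0|\leq3^n\|\zeta\|_\infty$.

Consider the grid of points $\xi$ whose $d3^n$ scalar coordinates are multiples of $1/\lceil3^n/\delta\rceil$. Given $y\in\cY_n$, we can write $\Phi_n(y)=\xi+\zeta$ with $\xi$ in the grid and $\|\zeta\|_\infty\leq3^{-n}\delta$. Then $y_0-y_0^\zeta$ lies in $Z_\xi$ and is within distance $\delta$ of $y_0$.

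(2) Fix $\xi$ and $\delta>0$. Using a countable dense subset of $\Phi_n^{-1}(\xi)$, choose $y'\in\Phi_n^{-1}(\xi)$ as a measurable function of $y$, so that
\[
|y_0-y_0'|\leq\dist(y_0,Z_\xi)+\delta .
\]
Let $\tilde y=y-y'$. Since $p$ maps $\T^d$ onto itself, $\Phi_n(y)$ is Haar distributed, and hence so is $\Phi_n(\tilde y)=\Phi_n(y)-\xi$. By Proposition \ref{Prop:Recursion} and (D2), the average of $D$ over the $d4^n$ scalar coordinates of $\tilde y_0$ is at most $\log25$. By (D4) and the convexity of $-\log$,
\[
-\log\bigl(2e\,\E|\tilde y_0|\bigr)\leq\log25 .
\]
Thus $\E|\tilde y_0|\geq1/(50e)$, and we let $\delta$ tend to zero.
\end{proof}

\section{Actions of groups containing $G$}\label{Sect:Proofs}

If $G\subset\Gamma$, each equation defining $X_f^\Gamma$ involves a single left coset of $G$. Hence $X_f^\Gamma$ is a product of copies of $X_f^G$, one for each coset, and the action of $\Gamma$ is co-induced from that of $G$. Under Haar measure the restrictions to distinct cosets are independent.

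\begin{proof}[Proof of Theorem \ref{Thm:Main}]
By Proposition \ref{Prop:Entropy}, the topological entropy of $X_f^G$ is $\frac14\log5$. Co-induction from an infinite subgroup of an amenable group preserves topological entropy \cite{DZ}, and for algebraic actions of amenable groups the topological entropy equals the entropy of Haar measure \cite{Den}. This gives (1).

By Proposition \ref{Prop:Dense} and the product structure, the summable points are dense in $X_f^\Gamma$. Lemma \ref{Lemma:CPE} gives (2).

A Bernoulli shift over $\Gamma$ is a Bernoulli shift over any subgroup, with a larger base. To prove (3) it is therefore enough to show that, for Haar distributed $x\in X_f^G$, the process $(x_0(\lambda))_{\lambda\in\Lambda}$ is not a factor of a Bernoulli shift over $\Lambda$.

Take $d=1$ and $\kappa=1$. Restricting the layers $x_0,\dots,x_n$ to $\Lambda_n$ gives a random element of $\cY_n$. We check that it satisfies the hypothesis of Theorem \ref{Thm:Bound}(2). Extend a word $w\in S^n$ to $\Z$ by using the letter $\chi_0$ in all other positions, so that $\chi_w$ becomes a character of $\Lambda$. Any $\theta_n\in\R$ extends to a two-sided real solution of $\theta_j=4p^{\varepsilon(w_j)}\theta_{j+1}$. The layers $\chi_w\theta_j$, reduced modulo one, form a point of $X_f^G$. At this point $c_w=4^n\theta_n$, and $c_{w'}=0$ for all other $w'\in S^n$. The homomorphism $(c_w)_{w\in S^n}:X_f^G\to\T^{S^n}$ is therefore onto, and it carries Haar measure to Haar measure.

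Suppose that $x_0$ is a factor of a Bernoulli shift. Take $\delta=10^{-3}$, and let $\eta$ be given by Lemma \ref{Lemma:Concentration}. The family in Theorem \ref{Thm:Bound}(1) has $\exp(O(n3^n))$ members, which is less than $\frac12\exp(\eta4^n)$ for large $n$. The lemma, with $I=\Lambda_n$, then provides $\xi$ such that
\[
\E\dist(x_0|_{\Lambda_n},Z_\xi)\leq4\delta<\frac1{50e}.
\]
This contradicts Theorem \ref{Thm:Bound}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Many}]
Write the lamplighter group as $L=\F_2[s^{\pm1}]\rtimes\langle\tau\rangle$, where $\tau$ acts by multiplication by $s$. For $k\geq0$ let $g_k=1+s^{2k+1}$. The assignment
\[
u\mapsto g_k,\qquad v\mapsto s^2g_k,\qquad t\mapsto\tau^4
\]
defines an isomorphism of $G$ onto a subgroup $G_k$ of $L$, under which $\Lambda$ corresponds to $\Lambda^{(k)}=g_k\F_2[s^{\pm2}]$. Let $f_k\in\Z[L]$ be the image of $f$. By Theorem \ref{Thm:Main}, $X_{f_k}$ has the stated entropy properties, and as a $\Lambda^{(k)}$-action it is not a factor of a Bernoulli shift.

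Let $l\neq k$. A conjugate of $G_l$ meets $\F_2[s^{\pm1}]$ in $s^i\Lambda^{(l)}$ for some $i$. Write each element of $\F_2(s)$ as $\alpha+\beta s$ with $\alpha,\beta\in\F_2(s^2)$. On nonzero elements of $\Lambda^{(k)}$ the ratio $\beta/\alpha$ equals $s^{2k}$. On nonzero elements of $s^i\Lambda^{(l)}$ it equals $s^{2l}$ if $i$ is even, and $s^{-2l-2}$ if $i$ is odd. Hence $\Lambda^{(k)}$ meets every conjugate of $G_l$ trivially, and so acts freely on $L/G_l$.

Let $Q\subset L$ be the union of one coset from each orbit. For Haar distributed $x\in X_{f_l}$, the restrictions $(\lambda x)|_Q$, $\lambda\in\Lambda^{(k)}$, are i.i.d.\ and determine $x$. Thus $X_{f_l}$ is a Bernoulli shift over $\Lambda^{(k)}$, and $X_{f_k}$ cannot be a factor of it.
\end{proof}

\section{The connected example}\label{Sect:Connected}

\begin{proof}[Proof of Theorem \ref{Thm:Connected}]
Let $\ell$ be a prime. The ring $\F_\ell[G']$ is a free module over the central domain $\F_\ell[z^{\pm1}]$, in which $p=5+4z$ is nonzero. By \eqref{Eqn:Identities}, $a$ is not a zero divisor in $\F_\ell[G']$. Considering terms of lowest degree in $t$, we see that $f'$ is not a zero divisor there either.

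Consequently, if $\ell g=g'f'$ with $g,g'\in\Z[G']$, then $\ell$ divides $g'$, and $g\in\Z[G']f'$. The dual group $\Z[G']/\Z[G']f'$ is thus torsion-free, which means that $X_{f'}$ is connected. It also follows that $f'$ is not a zero divisor in $\Z[G']$. For an amenable group this implies that the principal action has finite entropy \cite{CL}. Completely positive entropy follows from Lemma \ref{Lemma:CPE} and Proposition \ref{Prop:Dense}.

To see that the action is not a factor of a Bernoulli shift, we reduce to Theorem \ref{Thm:Bound} by truncating in the $z$ direction. For $d\geq1$ let $\bar z$ be the nilpotent matrix
\[
\bar z(\theta_1,\dots,\theta_d)=(0,\theta_1,\dots,\theta_{d-1}).
\]
Let $\bar p,\bar a,\bar b$ and $\cY_n$ be defined using $\bar\kappa=1+\bar z$. Then $\bar p=5+4\bar z$ has determinant $5^d$. By the geometric series, $\bar p^{-1}$ has norm at most one on both $\ell^\infty$ and $\ell^1$. In particular \eqref{Eqn:Assumption} holds.

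Let $x\in X_{f'}$ be Haar distributed. For $\lambda\in\Lambda_n$ and $0\leq j\leq n$, let $\bar x_j(\lambda)\in\T^d$ consist of the coordinates $1,\dots,d$ of $x_j(\lambda)\in\T^\Z$. Since $a$ and $b$ have degree one in $z$, the values of
\[
\bar a^{(j)}\bar x_j-\bar b^{(j)}\bar x_{j+1}\qquad(0\leq j<n)
\]
vanish except in their first coordinate. Let $\beta_j:\Lambda_n\to[-\frac12,\frac12)^d$ be the real lift of this function, so that $\|\beta_j\|_{\ell^1}\leq4^n$. Define real-valued layers by
\[
\rho_n=0,\qquad\rho_j=(\bar a^{(j)})^{-1}\bigl(\bar b^{(j)}\rho_{j+1}+\beta_j\bigr).
\]
By \eqref{Eqn:Identities}, $\bar a^{-1}=\bar p^{-1}(\bar p-\bar\kappa\sigma)$. The $\ell^1$ operator norms of $\bar a^{-1}$ and $\bar b$ are therefore bounded by an absolute constant, and $\|\rho_0\|_{\ell^1}\leq C_n$ with $C_n$ independent of $d$ and $x$. Put $y=\bar x-\rho$ modulo one. Then
\[
y\in\cY_n,\qquad y_n=\bar x_n,\qquad|y_0-\bar x_0|\leq C_n/d .
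\]

The family $(c_w(y))_{w\in S^n}$ is Haar distributed. Indeed, it depends only on $\bar x_n$, and the argument in the proof of Theorem \ref{Thm:Main} applies with $\theta_j\in\ell^\infty(\Z)$, because $p$ is invertible on $\ell^\infty(\Z)$.

Suppose that $X_{f'}$ is a factor of a Bernoulli shift over $G'$. Take $\delta=10^{-3}$, and let $\eta$ be given by Lemma \ref{Lemma:Concentration} for the process $x$. Choose $n$ so that
\[
3^n\log\lceil2\cdot3^n/\delta\rceil+\log2\leq\eta4^n,
\]
and then choose $d\geq2C_n/\delta$. The layer $\bar x_0$ is the restriction of $x$ to a set $I\subset G'$ of size $d4^n$. By Theorem \ref{Thm:Bound}(1), applied with $\delta/2$, it is always within distance $\delta$ of one of at most $\frac12e^{\eta|I|}$ sets $Z_\xi$. The lemma provides $\xi$ with $\E\dist(\bar x_0,Z_\xi)\leq4\delta$. Then
\[
\E\dist(y_0,Z_\xi)\leq5\delta<\frac1{50e},
\]
contrary to Theorem \ref{Thm:Bound}(2).
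\end{proof}

\appendix

\section{The value of the entropy}\label{Sect:Entropy}

\begin{prop}\label{Prop:Entropy}
The topological entropy of the action of $G$ on $X_f^G$ is $\frac14\log5$.
\end{prop}

\begin{proof}
The sets $F_n=\{\lambda t^j:\lambda\in\Lambda_n,\ 0\leq j<n\}$ form a right F{\o}lner sequence, and $|F_n|=n4^n$. The topological entropy is the limit, as $\delta\to0$, of the exponential growth rate relative to $|F_n|$ of the largest $\delta$-separated sets for the pseudometric $\max_{g\in F_n}\|x(g)-x'(g)\|$; see \cite{Den}.

Take $d=1$ and $\kappa=1$, and let $K_n=\{y\in\cY_n:y_n=0\}$. On $\T^{\Lambda_n}$ each $a^{(j)}$, $0\leq j<n$, is onto, and its kernel has $5^{4^{n-1}}$ elements. Hence
\[
\log|K_n|=n4^{n-1}\log5=\tfrac14|F_n|\log5 .
\]

For the lower bound, note that each $y\in K_n$ extends to a point of $X_f^G$. To see this, extend by zero in all layers $j\geq0$, and solve \eqref{Eqn:Layers} successively for $j=-1,-2,\ldots$. In the highest layer where two elements of $K_n$ differ, their difference is annihilated by $a^{(j)}$, and hence by $5$. The extensions are therefore $\frac15$-separated on $F_n$.

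For the upper bound, let $x\in X_f^G$, and lift $x_n|_{\Lambda_n}$ to $s\in[-\frac12,\frac12]^{\Lambda_n}$. Let
\[
P=a^{-1}b=\tfrac15\sigma+10(1-uv),\qquad P_k=P^{(n-k)}\cdots P^{(n-1)}.
\]
There is $y\in K_n$ such that $x_{n-k}=y_{n-k}+P_ks$ modulo one on $\Lambda_n$, for $1\leq k\leq n$. The operator $P_k$ has rank $4^n(3/4)^k$ and $\ell^\infty$ norm at most $21^k$. The possible values of $P_ks$ are therefore covered by at most $(1+21^k/\delta)^{4^n(3/4)^k}$ balls of radius $\delta$ in $\ell^\infty$. It follows that the logarithm of the size of a $3\delta$-separated set is at most
\[
\log|K_n|+4^n\sum_{k\geq1}\Bigl(\frac34\Bigr)^k\log\Bigl(1+\frac{21^k}\delta\Bigr).
\]
The series converges, so the second term is $o(|F_n|)$.
\end{proof}

\end{document}
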